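\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Sg}{\mathfrak{S}}
\newcommand{\Bt}{\widetilde{B}}

\title{On Hodge theoretic maps to the moduli space of curves}
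\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give Hodge theoretic criteria for a surface bundle over a smooth complex quasi-projective variety to be an algebraic family of curves. A bundle with non-elementary monodromy is algebraic if and only if the $L^2$-cohomology of the universal cover of its fiber underlies a polarized variation of Hodge structure of weight one, and every such variation is geometric. When the monodromy has finite index in the mapping class group, it is enough to ask the same of the cohomology of the finite covers of the fiber. This is a Hodge theoretic version of the anabelian Hom-conjecture with target $\M_g$. We also show that a non-isotrivial family of curves deforms with its base exactly when the Jacobians of its finite covers do, and we characterize its algebraic sections among the topological ones.
\end{abstract}

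\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper asks which homomorphisms to the mapping class group come from algebraic geometry. Throughout, $B$ is a smooth connected complex quasi-projective variety with universal cover $\Bt$ and fundamental group $\Pi$. Let $\Sigma$ be a closed oriented surface of genus $g\geq 2$, with fundamental group $\Gamma$, mapping class group $\Mod_g=\Aut^+(\Gamma)/\Gamma$ and Teichm\"uller space $\T$. A $\Sigma$-bundle over $B$ is determined by its monodromy
$$\rho\colon \Pi\to\Mod_g.$$
We call $\rho$ \textit{algebraic} if it is the monodromy of a smooth projective family of curves over $B$, that is, if it is induced by a morphism $B\to\M_g$.

Grothendieck expected hyperbolic curves and the moduli stacks $\M_{g,n}$ to be anabelian, so that morphisms into them can be read off from fundamental groups with their Galois action. Mochizuki \cite{Moc99} proved this for dominant maps to hyperbolic curves. Xu \cite{Xu24,Xu25} proposed analogues over $\C$ in which variations of Hodge structure replace the Galois action. Wang \cite{Wan26} proved such an analogue when the target is a compact hyperbolic curve or ball quotient. Those targets are uniformized by a period domain, so a single period map produces the required morphism. For $\M_g$ one meets the Schottky problem instead. Hodge theory produces families of abelian varieties, and one has to show that they are Jacobians. We do this by using all the covers of $\Sigma$ in a tower at once.

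Fix characteristic subgroups $\Gamma_1\supset\Gamma_2\supset\cdots$ of $\Gamma$, of finite index $d_k$ and with trivial intersection, and put $\Gamma_\infty=1$. Let $\Sigma_k\to\Sigma$ be the cover attached to $\Gamma_k$. For finite $k$ let $H_k=H^1(\Sigma_k,\C)$. Let $H_\infty$ be the reduced $L^2$-cohomology of $\Sigma_\infty$, the space of closed $L^2$ one-forms modulo the closure of $dC_c^\infty$. The group $\Aut^+(\Gamma)$ acts on each $H_k$, preserving complex conjugation and the Hermitian form $h(\alpha,\beta)=i\int\alpha\wedge\overline\beta$.

\begin{definition}\label{def:variation}
Let $k\leq\infty$. A \textit{Hodge structure} on $H_k$ is a closed $\Gamma$-invariant subspace $F$ such that $H_k=F\oplus\overline F$ is an $h$-orthogonal decomposition and $h|_F$ is an inner product defining the topology of $F$. The Hodge structures form a Siegel disc $\Sg_k$ on which $\Mod_g$ acts. A \textit{variation of level $k$} for $\rho$ is a $\rho$-equivariant holomorphic map $W_k\colon\Bt\to\Sg_k$. We say that $\rho$ is \textit{of Hodge type} if it has a variation of every finite level.
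\end{definition}

A variation of finite level $k$ makes the bundle of real tori $H^1(\Sigma_k,\R/\mathbb Z)$ into a family of principally polarized abelian varieties, compatibly with the deck group. Holomorphic one-forms define equivariant holomorphic period maps $P_k\colon\T\to\Sg_k$, so an algebraic $\rho$ has variations of all levels $k\leq\infty$.

Recall that $\rho$ is \textit{non-elementary} if its image contains two independent pseudo-Anosov classes. The monodromy of every non-isotrivial family is non-elementary (see \cite{Shi97} and \cite[section 5.1.3]{DW07}), so nothing is lost by restricting to this case. The disc $\Sg_\infty$ is infinite dimensional, and only $3g-3$ of its dimensions come from Riemann surfaces. Our first theorem says that a variation is nevertheless confined to these.

\begin{theorem}\label{thm:L2}
Let $\rho\colon\Pi\to\Mod_g$ be non-elementary. Every variation of level $\infty$ for $\rho$ has the form $P_\infty\circ u$ for a unique $\rho$-equivariant holomorphic map $u\colon\Bt\to\T$. In particular, $\rho$ is algebraic if and only if it has a variation of level $\infty$.
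\end{theorem}

When $B$ is a compact curve, this characterizes the Kodaira fibrations among all surface bundles over $B$. The next theorem involves only variations of finite rank.

\begin{theorem}\label{thm:Hom}
Suppose that the image of $\rho$ contains the monodromy group of some non-isotrivial family of curves, over any base. Then $\rho$ is algebraic if and only if it is of Hodge type.
\end{theorem}

Two cases are worth stating separately. The first is the Hom-form of the anabelian statement for $\M_g$. The second is a non-abelian variational Hodge theorem.

\begin{corollary}\label{cor:Hom}\hfill
\begin{enumerate}
\item Monodromy gives a bijection from the isomorphism classes of morphisms $B\to\M_g$ whose monodromy has finite index to the conjugacy classes of homomorphisms $\Pi\to\Mod_g$ of Hodge type whose image has finite index.
\item Let $\rho_0$ be the monodromy of a non-isotrivial family of curves over $B_0$, and let $\theta\colon\pi_1(B)\to\pi_1(B_0)$ be surjective. Then $\rho_0\circ\theta$ is algebraic if and only if it is of Hodge type.
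\end{enumerate}
\end{corollary}

In (2) one can take $B$ to be a deformation of $B_0$. Thus the only obstruction to deforming a Kodaira fibration together with its base is the obstruction to deforming the Jacobians of its finite covers. The latter is a condition of the kind that defines Simpson's non-abelian Hodge locus \cite[section 12]{Sim97}.

There are also finite rank criteria with no largeness assumption. The Hodge metrics of two points $F,F'\in\Sg_k$ can be diagonalized simultaneously, and the ratios come in pairs $\lambda_i^{\pm1}$ with $\lambda_i\geq1$. Put
$$a_k(F,F')=\frac1{d_k}\sum_i\frac{4\lambda_i}{(1+\lambda_i)^2}.$$
This number is small when the two metrics are far apart in most directions. We call a sequence of variations $(W_k)_{k<\infty}$ \textit{nondegenerate} if
$$\inf_{b,b'\in\Bt}\ \limsup_{k\to\infty}\ a_k\big(W_k(b),W_k(b')\big)=0.$$

\begin{theorem}\label{thm:finite}
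For a non-elementary $\rho$, the following are equivalent:
\begin{enumerate}
\item $\rho$ is algebraic;
\item $\rho$ has variations $(W_k)_{k<\infty}$ that are geometric at one point, meaning that for some $b\in\Bt$ and $\tau\in\T$ one has $W_k(b)=P_k(\tau)$ for all $k$;
\item $\rho$ has a nondegenerate sequence of variations $(W_k)_{k<\infty}$.
\end{enumerate}
\end{theorem}

In section \ref{sec:marked} we extend all three theorems to $\M_{g,n}$ and apply them to sections.

\begin{remark}
Our hypothesis differs in two ways from the notion of Hodge theoretic map in \cite[section 6]{Xu25}. It asks for less, since no mixed Hodge structure is used. It also asks for more, since we prescribe the Hodge numbers and the polarization and, as in \cite{Wan26}, start from a homomorphism of topological fundamental groups. We make no claim about maps of Tannakian groups that are not induced by such a homomorphism.
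\end{remark}

We do not know whether the extra assumptions in Theorems \ref{thm:Hom} and \ref{thm:finite} can be dropped.

\begin{question}
Suppose the tower $(\Gamma_k)$ is cofinal among the subgroups of finite index. Is every homomorphism of Hodge type algebraic?
\end{question}

Already for $B=\C^*$, a positive answer includes the fact that a pseudo-Anosov class has infinite order on the homology of some finite cover, which follows from a theorem of Liu \cite{Liu20}.

The proofs go as follows. The period map $P_\infty$ is the Grunsky operator of univalent function theory, and the Bers embedding of $\T$ is a linear function of it. Applying the same linear function to a variation gives a bounded holomorphic map $\beta$ on $\Bt$. Along a random path, the monodromy orbit in $\T$ converges to a totally degenerate Kleinian group, whose Grunsky operator is unitary. This forces $\beta$ to have the same boundary values as the orbit. We deduce that $\beta$ takes values in $\T$ and is equivariant. For finite covers one must also prevent the Hodge metrics from drifting to infinity as $k$ grows, which we do by an asymptotic form of Deligne's semisimplicity theorem.

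Several of these ideas come from earlier work. The description of $P_\infty$ is due to Kirillov--Yuriev \cite{KY88}, Nag--Sullivan \cite{NS95} and Takhtajan--Teo \cite{TT06}. Shiga \cite{Shi84} used the Grunsky inequalities to study polynomial convexity of the Bers embedding. Imayoshi and Shiga \cite{IS88} used boundary values to prove that a family is \textit{determined} by its monodromy, and our argument can be seen as an existence counterpart of theirs. McMullen \cite{McM13} compared $\T$ with the Siegel spaces of finite covers. The subharmonicity used in section \ref{sec:finite} goes back to Kontsevich and Forni \cite{For02}. Finally, harmonic maps give holomorphic rigidity results for $\T$ in higher dimension \cite{DM21}, but that method gives no such conclusion when $B$ is a curve.

\section{Hodge structures on the cohomology of covers}\label{sec:prelim}

This section collects the linear algebra and the standard geometric facts that we need.

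A point $F\in\Sg_k$ defines the \textit{Hodge norm}
$$\|x\|_F^2=h(x',x')-h(x'',x''),\qquad x=x'+x''\in F\oplus\overline F.$$
Take $F$ as origin. Every other Hodge structure $F'$ is the graph of an operator $Z\colon F\to\overline F$. This identifies $\Sg_k$ with the open unit ball in the Banach space of symmetric $\Gamma$-equivariant operators.

Suppose $k$ is finite. There is an orthonormal basis $e_i$ of $F$ with $Ze_i=s_i\overline e_i$ and $0\leq s_i<1$. Write $\|x\|_{F'}^2=\langle Ax,x\rangle_F$ on $H_{k,\R}$. Then $e_i+\overline e_i$ and $\sqrt{-1}(e_i-\overline e_i)$ are eigenvectors of $A$, with eigenvalues $\lambda_i^{-1}$ and $\lambda_i=(1+s_i)/(1-s_i)$. In particular, the eigenvectors with eigenvalue less than $1$ span an isotropic subspace for the cup product, and
\begin{equation}\label{eq:overlap}
a_k(F,F')=d_k^{-1}\tr(1-Z^*Z).
\end{equation}

Now let $k\leq\infty$, and write an element $e\in\Aut^+(\Gamma)$ as a block matrix $(e_{ij})$ on $F\oplus\overline F$. It acts on graphs by
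$$e\cdot Z=(e_{21}+e_{22}Z)(e_{11}+e_{12}Z)^{-1}.$$

\begin{lemma}\label{lem:mobius}
This formula defines a map from the set of all operators $F\to\overline F$ of norm at most $1$ to itself, and this map preserves strong convergence. If $\|Z\|<1$, then for all $x\in F$
\begin{equation}\label{eq:mobius}
\|(e\cdot Z-e\cdot 0)x\|^2\leq\frac{\|x\|^2-\|(e\cdot0)x\|^2}{(1-\|Z\|)^2}.
\end{equation}
\end{lemma}

\begin{proof}
Since $e$ is invertible and preserves $h$, the blocks $e_{11}$ and $e_{22}$ are invertible, and
$$e_{11}^*e_{11}-e_{21}^*e_{21}=1,\quad e_{22}^*e_{22}-e_{12}^*e_{12}=1,\quad e_{11}^*e_{12}=e_{21}^*e_{22},\quad e_{11}e_{11}^*-e_{12}e_{12}^*=1.$$
The last relation gives $\|e_{11}^{-1}e_{12}\|<1$. Hence $(e_{11}+e_{12}Z)^{-1}$ is uniformly bounded for $\|Z\|\leq1$. As $e$ preserves the subspaces on which $h\geq0$, the first statement follows. The middle two relations give $e_{22}-e_{21}e_{11}^{-1}e_{12}=(e_{22}^*)^{-1}$, an operator of norm at most $1$. Therefore
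$$e\cdot Z-e\cdot0=(e_{22}^*)^{-1}\,Z\,(1+e_{11}^{-1}e_{12}Z)^{-1}\,e_{11}^{-1}.$$
The first relation gives $\|e_{11}^{-1}x\|^2=\|x\|^2-\|(e\cdot0)x\|^2$, and (\ref{eq:mobius}) follows.
\end{proof}

Choose a compactification of $B$ with normal crossing boundary, and fix a K\"ahler metric of Poincar\'e type on $B$. It is complete and has finite volume. Near the boundary it is comparable to the Poincar\'e metric of a product of discs and punctured discs, so it dominates a multiple of the Kobayashi pseudometric.

\begin{lemma}\label{lem:schwarz}
There is a constant $c$, depending only on $B$ and its metric, such that every variation $W_k$ of finite level satisfies
$$\|x\|_{W_k(b')}\leq \exp\big(c\dist(b,b')\big)\,\|x\|_{W_k(b)}.$$
In particular, if $e\in\Aut^+(\Gamma)$ lifts an element of $\rho(\Pi)$, then its operator norm for $\|\cdot\|_{W_k(b)}$ is bounded independently of $k$.
\end{lemma}

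\begin{proof}
Let $j\colon\D\to\Bt$ be a holomorphic disc, and take $W_k(j(0))$ as origin. The Schwarz lemma gives $\|W_k(j(t))\|\leq|t|$, so $\lambda_i\leq(1+|t|)/(1-|t|)$ for all $i$. Chaining discs gives the inequality for the Kobayashi pseudodistance. The last statement follows by equivariance.
\end{proof}

\begin{lemma}\label{lem:algebraic}
The homomorphism $\rho$ is algebraic if and only if there is a $\rho$-equivariant holomorphic map $\Bt\to\T$.
\end{lemma}

\begin{proof}
Such a map is a holomorphic family of curves over $B$ with monodromy $\rho$, and we must show that it is algebraic. On a finite \'etale Galois cover $B'$ of $B$ it gives a holomorphic map to the fine moduli space $\M_g[3]$. The composite with the Torelli map to $\mathcal A_g[3]$ is algebraic by Borel's theorem \cite{Bor72}. The Torelli map is quasi-finite, so the graph of $B'\to\M_g[3]$ is an irreducible analytic component of the variety $B'\times_{\mathcal A_g[3]}\M_g[3]$. It is therefore algebraic. The map is equivariant for the Galois group, so it descends to a morphism $B\to\M_g$.
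\end{proof}

\section{The Bers embedding as a period map}\label{sec:bers}

Here we explain how to recover a point of $\T$ from its periods by a linear formula. Fix $\tau_0\in\T$. We use it to identify $\Sigma_\infty$ with the unit disc $\D$, and we take $F_0=P_k(\tau_0)$ as the origin of $\Sg_k$.

Let $Q$ be the space of $\Gamma$-invariant holomorphic quadratic differentials on the exterior disc $\D^*$, with the $L^1$ norm on $\D^*/\Gamma$. It has dimension $3g-3$. For $q\in Q$, let $f_q(z)=z+O(1/z)$ be the meromorphic function on $\D^*$ with Schwarzian derivative $q$. It is equivariant for a homomorphism $\chi_q\colon\Gamma\to\PSL_2(\C)$ that depends holomorphically on $q$. Let $U\subset Q$ be the set where $f_q$ is univalent.

For $\tau\in\T$, let $w_\tau$ be the normalized quasiconformal homeomorphism of the sphere that is conformal on $\D^*$ and is holomorphic on $\D$ for a complex structure representing $\tau$. The Bers embedding sends $\tau$ to the Schwarzian derivative of $w_\tau|_{\D^*}$. We use it to regard $\T$ as a subset of $U$.

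The \textit{Grunsky matrix} $G(q)=(\sqrt{mn}\,c_{mn})_{m,n\geq1}$ is defined by the expansion at infinity
$$\log\frac{f_q(z)-f_q(\zeta)}{z-\zeta}=-\sum_{m,n\geq1}c_{mn}z^{-m}\zeta^{-n}.$$
Its entries are polynomials in $q$. Applying $6\,\partial_z\partial_\zeta$ and setting $z=\zeta$ gives
\begin{equation}\label{eq:schwarzian}
q=-6\sum_{m,n\geq 1} mn\,c_{mn}\,\zeta^{-m-n-2}\,d\zeta^2,
\end{equation}
so $G(q)$ determines $q$. A point $q\in U$ is \textit{totally degenerate} if $f_q(\D^*)$ is the whole domain of discontinuity of $\chi_q(\Gamma)$. We will use the following known results.

\begin{proposition}\label{prop:facts}\hfill
\begin{enumerate}
\item The set $U$ is compact, and $q\in U$ if and only if $\|G(q)\|\leq1$ on $\ell^2$. If $q\in U$ and the complement of $f_q(\D^*)$ has area zero, then $G(q)$ is unitary \cite[Chapter 3]{Pom75}.
\item For $q\in U$, the homomorphism $\chi_q$ is faithful with discrete image. If the image has no parabolic element, then either $q\in\T$ or $q$ is totally degenerate \cite{Ber70,Mas70}.
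\item If $q$ is totally degenerate, then the limit set of $\chi_q(\Gamma)$ has area zero (Thurston and Bonahon, see \cite{Bon86,Can93}). Hence $G(q)$ is unitary.
\item Suppose $\tau_n\in\T$ converges in Thurston's compactification to a projective measured lamination whose support $\Lambda$ is minimal and filling. Then every accumulation point of $\tau_n$ in $Q$ is totally degenerate, has no parabolics, and has ending lamination $\Lambda$ \cite{Bro01}.
\end{enumerate}
\end{proposition}

Brock's theorem says that $\Lambda$ is contained in the end-invariant of the limit, which is the union of its parabolic curves and ending laminations. This gives (4) because $\Lambda$ is filling.

At level $\infty$, the forms $e_n=d(z^n)/\sqrt{2\pi n}$ are an orthonormal basis of $F_0$. The next lemma is known \cite{KY88,NS95,TT06}, and we recall its short proof.

\begin{lemma}\label{lem:grunsky}
In the bases $(e_n)$ and $(\overline e_n)$, the operator $P_\infty(\tau)$ has matrix $G(\tau)$.
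\end{lemma}

\begin{proof}
The class in $H_\infty$ of an $L^2$ form $d\phi$ depends only on the boundary values of $\phi$. The $n$-th Faber polynomial $\Phi_n$ of $f_\tau$ satisfies $\Phi_n(f_\tau(z))=z^n+n\sum_mc_{mn}z^{-m}$ on $\D^*$. The function $\Phi_n\circ w_\tau$ is continuous across the unit circle. On $\D$ it is $\tau$-holomorphic with $L^2$ differential, and it has the same boundary values as $z^n+n\sum_m c_{mn}\overline z^m$. Hence the Hodge structure $P_\infty(\tau)$ contains $e_n+\sum_m\sqrt{mn}\,c_{mn}\overline e_m$.
\end{proof}

We now rewrite (\ref{eq:schwarzian}) in a way that makes sense at every level $k\leq\infty$. For $z\in\D$, let $\kappa_z\in F_0$ be the Bergman kernel vector, so that every $\alpha\in F_0$ pulls back to $\langle\alpha,\kappa_z\rangle\,dz$ on $\D$. Fix a compact fundamental domain $D\subset\D$ for $\Gamma$, and let $dm=i\,dz\wedge d\overline z$. For a $\Gamma$-equivariant operator $X\colon F_0\to\overline F_0$, put
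$$\|X\|_2^2=\int_D\|X\kappa_z\|^2\,dm.$$
For finite $k$ this equals $d_k^{-1}\tr X^*X$. The integral $\int_D\|\kappa_z\|^2dm$ is $g-1+1/d_k$ for finite $k$ and $g-1$ for $k=\infty$, so it is always at most $g$.

The expression $-12\pi\langle X\kappa_z,\overline{\kappa_z}\rangle\,d\overline z^2$ is a $\Gamma$-invariant antiholomorphic quadratic differential on $\D$. Substituting $\zeta=1/\overline z$ turns it into an element $S_k(X)\in Q$. The map $S_k$ is complex linear, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:Sbound}
\|S_k(X)\|\leq12\pi\sqrt g\,\|X\|_2\leq 12\pi g\,\|X\|.
\end{equation}
At level $\infty$ we have $\kappa_z=\sum_n\sqrt{n/2\pi}\;\overline z^{\,n-1}e_n$. So Lemma \ref{lem:grunsky} and (\ref{eq:schwarzian}) give
\begin{equation}\label{eq:inverse}
S_\infty(P_\infty(\tau))=\tau.
\end{equation}
Finally, in analogy with (\ref{eq:overlap}), define
$$a(\tau)=\int_D\big(\|\kappa_z\|^2-\|P_\infty(\tau)\kappa_z\|^2\big)\,dm.$$

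\begin{proposition}\label{prop:approx}
For every $\tau\in\T$, we have $S_k(P_k(\tau))\to\tau$ and $a_k(P_k(\tau_0),P_k(\tau))\to a(\tau)$ as $k\to\infty$.
\end{proposition}

This is a consequence of Kazhdan's theorem on Bergman kernels. Its proof is independent of the rest of the paper and is given in the Appendix.

\section{Boundary values and the $L^2$ criterion}\label{sec:boundary}

The aim of this section is the following criterion, on which all three theorems rest. We assume that $\rho$ is non-elementary, and write $\gamma\tau$ for $\rho(\gamma)\tau$.

\begin{proposition}\label{prop:criterion}
Let $\beta\colon\Bt\to Q$ be a bounded holomorphic map. Suppose that for every $b\in\Bt$ and every sequence $\gamma_n\in\Pi$,
\begin{equation}\label{eq:star}
a(\gamma_n\tau_0)\to0\quad\Longrightarrow\quad\beta(\gamma_nb)-\gamma_n\tau_0\to0\ \text{ in }Q.
\end{equation}
Then $\beta$ takes values in $\T$ and is $\rho$-equivariant. There is at most one such $\beta$.
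\end{proposition}

Boundary values will be taken along random walks. Given a probability measure $\nu$ on $\Pi$, the associated random walk is $\gamma_n=\delta_1\cdots\delta_n$, where the $\delta_i$ are independent with law $\nu$. We need two known results.

\begin{proposition}\label{prop:walks}\hfill
\begin{enumerate}
\item For each $b\in\Bt$ there is a measure $\nu$ with support $\Pi$ such that $f(\gamma_nb)$ is a martingale for every bounded holomorphic function $f$ on $\Bt$. In particular, $f(\gamma_nb)$ converges almost surely, and $f(b)=\E[\lim f(\gamma_nb)]$.
\item For any $\nu$ with support $\Pi$, the sequence $\gamma_n\tau_0$ converges almost surely in Thurston's compactification to a minimal, filling, uniquely ergodic lamination. The law of the limit has no atoms.
\end{enumerate}
\end{proposition}

Part (1) is the Furstenberg--Lyons--Sullivan discretization \cite[Theorem 5]{LS84}; see also \cite[Theorem C]{BP19}. It applies because a complete manifold of finite volume is recurrent, and holomorphic functions are harmonic for a K\"ahler metric. Part (2) is due to Kaimanovich and Masur \cite[Theorem 2.2.4]{KM96}.

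\begin{lemma}\label{lem:atozero}
If $\tau_n\in\T$ converges to a minimal filling lamination, then $a(\tau_n)\to0$. In particular, $\inf_{\gamma\in\Pi}a(\gamma\tau_0)=0$.
\end{lemma}

\begin{proof}
Since $U$ is compact, we may assume that $\tau_n\to q$ in $Q$. By Proposition \ref{prop:facts}, $G(q)$ is unitary. The contractions $G(\tau_n)$ converge to it entry by entry, hence weakly. Weak convergence of contractions to an isometry is strong convergence. So $a(\tau_n)\to0$ by dominated convergence. The last statement follows from Proposition \ref{prop:walks}(2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:criterion}]
Fix $b\in\Bt$, and let $\gamma_n$ be the random walk attached to $b$ by Proposition \ref{prop:walks}(1). Almost surely $\beta(\gamma_nb)$ converges to a point $q_\infty\in Q$. By Lemma \ref{lem:atozero} and (\ref{eq:star}), we also have $\gamma_n\tau_0\to q_\infty$. Hence $q_\infty$ does not depend on $\beta$, and the formula $\beta(b)=\E[q_\infty]$ proves uniqueness.

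By Proposition \ref{prop:facts}(4), the point $q_\infty$ is almost surely totally degenerate without parabolics. Its ending lamination determines the limit of $\gamma_n\tau_0$ in Thurston's compactification, by unique ergodicity. So $q_\infty$ is not almost surely constant.

We now show that $\beta(b)\in\T$. Each entry of $G\circ\beta$ is a bounded holomorphic function, so
\begin{equation}\label{eq:average}
G(\beta(b))=\E[G(q_\infty)].
\end{equation}
The right side is an average of unitary operators. Thus $\|G(\beta(b))\|\leq1$ and $\beta(b)\in U$. Since $b$ was arbitrary, $\beta(\Bt)\subset U$.

Let $\sigma\in\Gamma$ be nontrivial. The holomorphic function $t\mapsto\tr^2\chi_{\beta(t)}(\sigma)$ on $\Bt$ omits the interval $[0,4)$, because a discrete torsion-free group has no elliptic element. If it took the value $4$, it would be constant by the open mapping theorem. Then $\chi_{q_\infty}(\sigma)$ would be parabolic, which it is not. So $\chi_{\beta(b)}(\Gamma)$ has no parabolics, and $\beta(b)$ lies in $\T$ or is totally degenerate.

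In the second case $G(\beta(b))$ would be unitary. Since the unit ball of a Hilbert space is strictly convex, (\ref{eq:average}) would give $G(q_\infty)=G(\beta(b))$ almost surely. Then $q_\infty$ would be almost surely constant, a contradiction. Hence $\beta(b)\in\T$.

It remains to prove equivariance. Fix $\gamma\in\Pi$ and put $\beta'(t)=\gamma^{-1}\beta(\gamma t)$. This is a bounded holomorphic map $\Bt\to\T\subset Q$. Consider a sample path as above along which $\beta'(\gamma_nb)$ also converges. The points $\gamma\gamma_n\tau_0$ converge to a minimal filling lamination, so along a subsequence they converge in $Q$ to a point $q'$ with $G(q')$ unitary. By Lemma \ref{lem:atozero} and (\ref{eq:star}), $\beta(\gamma\gamma_nb)$ converges to $q'$ along the same subsequence. Therefore $G(\gamma\gamma_n\tau_0)$ and $G(\beta(\gamma\gamma_nb))$ both converge strongly to $G(q')$.

Now apply $\rho(\gamma)^{-1}$. By Lemmas \ref{lem:mobius} and \ref{lem:grunsky}, the operators $G(\gamma_n\tau_0)$ and $G(\beta'(\gamma_nb))$ have the same limit along the subsequence. It follows that $\lim\beta'(\gamma_nb)=q_\infty$ almost surely. Taking expectations gives $\beta'(b)=\beta(b)$.
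\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:L2}]
Let $W$ be a variation of level $\infty$. If $e$ lifts $\rho(\gamma)$, then $W(\gamma b)=e\cdot W(b)$ and $P_\infty(\gamma\tau_0)=e\cdot0$. Apply (\ref{eq:mobius}) to $x=\kappa_z$ and integrate over $D$. This gives
\begin{equation}\label{eq:key}
\|W(\gamma b)-P_\infty(\gamma\tau_0)\|_2\leq\frac{a(\gamma\tau_0)^{1/2}}{1-\|W(b)\|}.
\end{equation}
By (\ref{eq:Sbound}) and (\ref{eq:inverse}), the bounded holomorphic map $u=S_\infty\circ W$ satisfies (\ref{eq:star}). So $u$ is an equivariant holomorphic map to $\T$, and $\rho$ is algebraic by Lemma \ref{lem:algebraic}.

The map $W'=P_\infty\circ u$ is another variation, so it also satisfies (\ref{eq:key}). Hence $\|(W-W')(\gamma_nb)\|_2\to0$ almost surely. The norm $\|\cdot\|_2$ comes from an inner product, and $W-W'$ is bounded and holomorphic. Proposition \ref{prop:walks}(1), applied to the inner product of $W-W'$ with $(W-W')(b)$, gives $W(b)=W'(b)$.

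Finally, let $u'\colon\Bt\to\T$ be any equivariant holomorphic map. Applying the first paragraph to the variation $P_\infty\circ u'$ shows that $u'$ satisfies (\ref{eq:star}). So $u'=u$.
\end{proof}

\begin{remark}\label{rem:unique}
The last step shows that a non-elementary $\rho$ admits at most one equivariant holomorphic map $\Bt\to\T$. This recovers the rigidity theorem of \cite{IS88}.
\end{remark}

\section{Finite covers and rigidity of Hodge metrics}\label{sec:finite}

We turn to Theorems \ref{thm:Hom} and \ref{thm:finite}. The difficulty is that the factor $(1-\|W_k(b)\|)^{-1}$ in the analogue of (\ref{eq:key}) could be unbounded in $k$. It will be enough to control it outside a small proportion of directions.

\begin{definition}
Two sequences $F_k,F'_k\in\Sg_k$ are \textit{close} if for every $\varepsilon>0$ there is an $R$ such that, for all large $k$, at most $\varepsilon d_k$ of the numbers $\lambda_i$ attached to $(F_k,F'_k)$ exceed $R$.
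\end{definition}

By the min-max principle, this says that $\|x\|^2_{F'_k}\leq R\|x\|^2_{F_k}$ on a subspace of $H_{k,\R}$ of codimension at most $\varepsilon d_k$. So closeness is an equivalence relation. For variations $W_k$, Lemma \ref{lem:schwarz} shows that the class of $(W_k(b))$ does not depend on $b$.

\begin{proposition}\label{prop:close}
Let $\rho$ be non-elementary, with variations $W_k$ of all finite levels. If $(W_k(b))$ is close to $(P_k(\tau_0))$, then $\rho$ is algebraic.
\end{proposition}

\begin{proof}
By (\ref{eq:Sbound}) and Montel's theorem, a subsequence of the maps $S_k\circ W_k$ converges to a bounded holomorphic map $\beta\colon\Bt\to Q$. We check (\ref{eq:star}).

Fix $b$ and $\varepsilon>0$. There is an $r<1$ such that, for large $k$, at most $\varepsilon d_k$ singular values of $W_k(b)$ exceed $r$. Let $Z_k$ be obtained from $W_k(b)$ by replacing these singular values by zero. Let $e$ lift $\rho(\gamma)$. The graphs of $Z_k$ and $W_k(b)$ meet in codimension at most $\varepsilon d_k$, and so do their images under $e$. Thus $e\cdot W_k(b)-e\cdot Z_k$ has rank at most $\varepsilon d_k$ and norm at most $2$. Combining this with (\ref{eq:mobius}) for $Z_k$ and with (\ref{eq:overlap}), we get
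$$\|W_k(\gamma b)-P_k(\gamma\tau_0)\|_2\leq2\sqrt\varepsilon+\frac{a_k(P_k(\tau_0),P_k(\gamma\tau_0))^{1/2}}{1-r}.$$
Apply $S_k$ and let $k\to\infty$. By Proposition \ref{prop:approx},
$$\|\beta(\gamma b)-\gamma\tau_0\|\leq12\pi\sqrt g\left(2\sqrt\varepsilon+\frac{a(\gamma\tau_0)^{1/2}}{1-r}\right).$$
Here $r$ does not depend on $\gamma$ and $\varepsilon$ is arbitrary, so (\ref{eq:star}) holds. We conclude by Proposition \ref{prop:criterion} and Lemma \ref{lem:algebraic}.
\end{proof}

Closeness will come from the following rigidity statement.

\begin{proposition}\label{prop:rigidity}
Let $(W_k)$ be a nondegenerate sequence of variations for $\rho$. Let $F_k\in\Sg_k$ be such that every lift $e$ of an element of $\rho(\Pi)$ has operator norm for $\|\cdot\|_{F_k}$ bounded independently of $k$. Then $(F_k)$ is close to $(W_k(b))$.
\end{proposition}

In a polarized variation of weight one, an invariant real isotropic subspace lies in the unitary part. The proof of the proposition rests on an asymptotic version of this fact. Write $\|\cdot\|_t$ for the Hodge norm of $W_k(t)$. We call a sequence of subspaces $N_k\subset H_{k,\R}$ \textit{almost invariant} if, for every $e$ as above, the map $N_k\to H_{k,\R}/N_k$ induced by $e$ has Hilbert--Schmidt norm $o(\sqrt{d_k})$ for $\|\cdot\|_t$. By Lemma \ref{lem:schwarz}, this condition does not depend on $t$.

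\begin{lemma}\label{lem:isotropic}
Let $(W_k)$ be variations for $\rho$. Suppose that along a subsequence there are almost invariant isotropic subspaces $N_k$ with $\dim N_k/d_k\to\delta$. Then $\limsup_k a_k(W_k(b),W_k(t))\geq\delta$ for all $b,t\in\Bt$.
\end{lemma}

\begin{proof}
Fix $b$. Choose a basis $x_1,\dots,x_m$ of $N_k$ that is orthonormal for $\|\cdot\|_b$, and note that $m\leq gd_k$. Define
$$\varphi_k(t)=d_k^{-1}\log\det\big(\langle x_i,x_j\rangle_t\big).$$
Then $\varphi_k(b)=0$, and the functions $\varphi_k$ are uniformly Lipschitz on $\Bt$ by Lemma \ref{lem:schwarz}.

\textit{Step 1: a lower bound.} Let $x'_i(t)$ be the component of $x_i$ in $W_k(t)$. Since $N_k$ is real and isotropic, $\langle x_i,x_j\rangle_t=2h(x_i'(t),x_j'(t))$. In particular, the vectors $v_i=\sqrt2\,x'_i(b)$ are orthonormal. Take $W_k(b)$ as origin, and write $W_k(t)$ as the graph of $Z(t)$. Put $\alpha_j=v_j+Z(t)v_j\in W_k(t)$ and
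$$M_{ij}(t)=h(\alpha_j,\sqrt2\,x'_i(t))=h(\alpha_j,v_i+\overline v_i)=\delta_{ij}-\langle Z(t)v_j,\overline v_i\rangle_b.$$
The matrix $M(t)$ is holomorphic in $t$, and $\|1-M(t)\|<1$. So the function $\psi_k=2d_k^{-1}\log|\det M|$ is pluriharmonic, is at most $2g\log2$, and vanishes at $b$.

The Cauchy--Schwarz inequality in $\bigwedge^mW_k(t)$ gives
$$|\det M(t)|^2\leq\det\big(\langle x_i,x_j\rangle_t\big)\cdot\det\big(h(\alpha_i,\alpha_j)\big).$$
We have $h(\alpha_i,\alpha_j)=\delta_{ij}-\langle Zv_i,Zv_j\rangle_b$, and $\det(1-Y)\leq \exp(-\tr Y)$ for $0\leq Y<1$. Hence
\begin{equation}\label{eq:support}
\varphi_k(t)-\psi_k(t)\ \geq\ \frac1{d_k}\sum_{i=1}^m\|Z(t)v_i\|_b^2\ \geq\ \max\Big\{0,\ \frac m{d_k}-a_k\big(W_k(b),W_k(t)\big)\Big\},
\end{equation}
where the last step uses (\ref{eq:overlap}). In particular, $\varphi_k$ is bounded below by a pluriharmonic function, with equality at $b$. Changing $b$ changes $\varphi_k$ only by a constant, so the same holds at every point. Therefore $\varphi_k$ is plurisubharmonic.

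\textit{Step 2: invariance.} Fix $\gamma\in\Pi$, and let $e$ lift $\rho(\gamma)^{-1}$, so that $\langle x,y\rangle_{\gamma t}=\langle ex,ey\rangle_t$. Let $C$ bound the norms of $e^{\pm1}$ for $\|\cdot\|_b$, and let $p$ be the orthogonal projection onto $N_k$. Consider the singular values of $pe|_{N_k}$ that are less than $1/(2C)$. On the span of the corresponding vectors we have $\|(1-p)ex\|_b\geq\|x\|_b/(2C)$. By almost invariance, there are only $o(d_k)$ such singular values.

Replace them by $1$. We obtain an automorphism $L_k$ of $N_k$ such that $L_k^{\pm1}$ are uniformly bounded and $e|_{N_k}-L_k$ has Hilbert--Schmidt norm $o(\sqrt{d_k})$. For fixed $t$, consider the Gram matrices of $(ex_i)$ and $(L_kx_i)$ for $\langle\ ,\ \rangle_t$. Their eigenvalues stay in a fixed compact subset of $(0,\infty)$, and their difference has trace norm $o(d_k)$. So their log-determinants differ by $o(d_k)$. That is,
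\begin{equation}\label{eq:invariance}
\varphi_k(\gamma t)=\varphi_k(t)+2d_k^{-1}\log|\det L_k|+o(1).
\end{equation}

\textit{Step 3: the limit.} Pass to a further subsequence. By the Arzel\`a--Ascoli theorem, $\varphi_k$ converges locally uniformly to a Lipschitz subharmonic function $\varphi$. By Harnack's principle, $\psi_k$ converges to a harmonic function $\psi$.

By (\ref{eq:invariance}), $\varphi(\gamma t)-\varphi(t)$ does not depend on $t$. So $d\varphi$ descends to a bounded one-form on $B$, and $\Delta\varphi$ descends to a non-negative measure. Let $\eta_R$ be a $1$-Lipschitz cutoff function on $B$ that equals $1$ on a ball of radius $R$ and vanishes outside the concentric ball of radius $R+1$. Since $B$ is complete and has finite volume,
$$\int_B\eta_R\,\Delta\varphi=-\int_B\langle d\eta_R,d\varphi\rangle\longrightarrow0\qquad\text{as }R\to\infty.$$
Hence $\varphi$ is harmonic. Now $\varphi-\psi$ is a non-negative harmonic function that vanishes at $b$, so it is identically zero. The lemma follows from (\ref{eq:support}).
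\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigidity}]
Write $\|x\|^2_{F_k}=\langle A_kx,x\rangle_b$ on $H_{k,\R}$. For an integer $j\geq2$, let $d_k\,\mu_k(j)$ be the number of eigenvalues of $A_k$ that are less than $1/j$. Suppose the two sequences are not close. Then along a subsequence, $\mu_k(j)$ converges to some $\mu(j)$ for every $j$, and the decreasing limit $\delta=\lim_j\mu(j)$ is positive. Choose a further subsequence $k=k(j)$ with
$$|\mu_k(j)-\mu(j)|+|\mu_k(j^2)-\mu(j^2)|<1/j.$$
Let $N_k$ be spanned by the eigenvectors of $A_k$ with eigenvalue less than $j^{-2}$. It is isotropic, and $\dim N_k/d_k\to\delta$. The number of eigenvalues in $[j^{-2},j^{-1})$ is $o(d_k)$.

Let $e$ lift an element of $\rho(\Pi)$, and let $C$ bound its norm for both $\|\cdot\|_b$ and $\|\cdot\|_{F_k}$. For $x\in N_k$, let $y$ be the component of $ex$ in the eigenspaces with eigenvalue at least $1/j$. Then
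$$\|y\|_b^2\leq j\,\|ex\|^2_{F_k}\leq jC^2\|x\|^2_{F_k}\leq C^2j^{-1}\|x\|_b^2.$$
So the map $N_k\to H_{k,\R}/N_k$ induced by $e$ is the sum of a map of norm $o(1)$ and a bounded map of rank $o(d_k)$. Thus $(N_k)$ is almost invariant. Lemma \ref{lem:isotropic} now contradicts nondegeneracy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Suppose $\rho$ is algebraic, with classifying map $u\colon\Bt\to\T$. The variations $W_k=P_k\circ u$ satisfy (2). Take $\tau_0=u(b)$. By Proposition \ref{prop:approx}, $a_k(W_k(b),W_k(\gamma b))$ tends to $a(\gamma\tau_0)$. So $(W_k)$ is nondegenerate by Lemma \ref{lem:atozero}, and (3) holds.

If (2) holds, apply Proposition \ref{prop:close} with $\tau_0=\tau$.

Suppose (3) holds. A $K$-quasiconformal map changes the $L^2$ norm of a one-form by a factor of at most $\sqrt K$. So each element of $\Aut^+(\Gamma)$ is bounded for $\|\cdot\|_{P_k(\tau_0)}$ independently of $k$. By Proposition \ref{prop:rigidity}, $(P_k(\tau_0))$ is close to $(W_k(b))$, and Proposition \ref{prop:close} applies.
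\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Hom}]
We use Proposition \ref{prop:rigidity} with the roles of the two sequences reversed. Let $(W_k)$ be variations for $\rho$. By assumption there is a non-isotrivial family over some base $B_1$, with classifying map $u_1$, whose monodromy $\rho_1$ has image contained in that of $\rho$. Since $\rho_1$ is non-elementary, so is $\rho$. Take $\tau_0$ in the image of $u_1$.

We have just seen that the variations $P_k\circ u_1$ for $\rho_1$ are nondegenerate. Put $F_k=W_k(b)$. By Lemma \ref{lem:schwarz} applied on $B$, each lift of an element of the image of $\rho_1$ is bounded for $\|\cdot\|_{F_k}$ independently of $k$. Proposition \ref{prop:rigidity}, applied on $B_1$, shows that $(W_k(b))$ is close to $(P_k(\tau_0))$. So $\rho$ is algebraic by Proposition \ref{prop:close}. The converse is given by the period maps.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Hom}]
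Every finite index subgroup of $\Mod_g$ contains the monodromy group of a non-isotrivial family, as one sees by pulling back any such family to a finite \'etale cover of its base. So (1) follows from Theorem \ref{thm:Hom} and Remark \ref{rem:unique}. In (2), the image of $\rho_0\circ\theta$ is the monodromy group of the given family.
\end{proof}

\section{Marked points and the section question}\label{sec:marked}

We now allow $n$ marked points and any genus with $3g-3+n>0$. Let $\Gamma$ be the fundamental group of the hyperbolic orbifold obtained by giving each marked point order $3$. Choose a torsion-free characteristic subgroup $\Gamma_1\subset\Gamma$ of finite index, and a tower of subgroups $\Gamma_k$ as before that are characteristic in $\Gamma_1$. The $\Sigma_k$ are now branched covers of $\Sigma$. Let $\mathcal G\subset\Aut(\Gamma)$ be the preimage of $\Mod_{g,n}\subset\operatorname{Out}(\Gamma)$. With $\mathcal G$ in place of $\Aut^+(\Gamma)$, all the definitions in the introduction make sense for $\rho\colon\Pi\to\Mod_{g,n}$.

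\begin{theorem}\label{thm:marked}
Theorems \ref{thm:L2}, \ref{thm:Hom} and \ref{thm:finite} hold for $\M_{g,n}$.
\end{theorem}

\begin{proof}
The group $\mathcal G/\Gamma_1$ maps to $\Mod(\Sigma_1)$, and $\T_{g,n}$ is the fixed locus of the deck group $\Gamma/\Gamma_1$ in $\T(\Sigma_1)$. Let $K$ be the kernel of the action of $\mathcal G/\Gamma_1$ on $H^1(\Sigma_1,\mathbb Z/3)$. It meets the deck group trivially, so it maps isomorphically onto a normal subgroup of finite index in $\Mod_{g,n}$.

On the normal subgroup $\Pi'=\rho^{-1}(K)$, we obtain a homomorphism $\rho'\colon\Pi'\to\Mod(\Sigma_1)$. It is non-elementary, since independent pseudo-Anosov classes lift to independent pseudo-Anosov classes. Variations for $\rho$ are variations for $\rho'$, and nondegeneracy means the same for both. The remaining hypotheses also pass to $\rho'$, since a non-isotrivial family of pointed curves gives a non-isotrivial family of branched covers after a finite \'etale base change.

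The necessity of each condition therefore follows from the unmarked case. Conversely, under each condition the unmarked case gives a $\rho'$-equivariant holomorphic map $u\colon\Bt\to\T(\Sigma_1)$. Let $\gamma\in\Pi$, and let $e\in\mathcal G/\Gamma_1$ lift $\rho(\gamma)$. Since $K$ is normal, $t\mapsto e^{-1}u(\gamma t)$ is again $\rho'$-equivariant. It equals $u$ by Remark \ref{rem:unique}. Taking $\gamma=1$ shows that $u$ takes values in $\T_{g,n}$, and taking $\gamma$ arbitrary shows that $u$ is $\rho$-equivariant.

Finally, the Jacobian of $\Sigma_1$ defines a quasi-finite map from the cover $\T_{g,n}/K$ of $\M_{g,n}$ to a Siegel modular variety. So the family is algebraic, by the proof of Lemma \ref{lem:algebraic}.
\end{proof}

Let $f\colon X\to B$ be a non-isotrivial smooth projective family of curves of genus $g\geq2$. Since $\pi_1(X)=\Pi\times_{\Mod_g}\Mod_{g,1}$, a splitting $s$ of $\pi_1(X)\to\Pi$ is the same as a lift $\rho_s\colon\Pi\to\Mod_{g,1}$ of the monodromy. Lee and Serv\'an showed in the appendix to \cite{Xu24} that a splitting need not come from an algebraic section. Hodge theory detects the ones that do.

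\begin{corollary}
The following are equivalent:
\begin{enumerate}
\item up to conjugation by the fundamental group of the fiber, $s$ is induced by an algebraic section of $f$;
\item $\rho_s$ has a variation of level $\infty$;
\item $\rho_s$ has a nondegenerate sequence of variations of finite level.
\end{enumerate}
\end{corollary}

\begin{proof}
An essential curve on a once-marked surface stays essential when the point is forgotten. So if the image of $\rho_s$ were reducible or virtually cyclic, the same would be true of the monodromy of $f$. Hence $\rho_s$ is non-elementary. By Theorem \ref{thm:marked}, each of (2) and (3) says that $\rho_s$ is induced by a morphism $B\to\M_{g,1}$. By Remark \ref{rem:unique}, the underlying marked family of curves is $f$. Such a morphism is therefore a section of $f$ inducing $s$.
\end{proof}

\section{Appendix: Proof of Proposition \ref{prop:approx}}

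Kazhdan's theorem says that, for any complex structure on $\Sigma$, the Bergman kernels of the $\Sigma_k$ pull back to kernels on $\Sigma_\infty$ that converge locally uniformly to the Bergman kernel of $\Sigma_\infty$; see \cite{Rho93} and \cite[Appendix]{McM13}. It is often stated on the diagonal. Convergence off the diagonal then follows from Montel's theorem, since a sesquiholomorphic kernel is determined by its diagonal values.

\begin{proof}[Proof of Proposition \ref{prop:approx}]
Represent $\tau_0$ and $\tau$ by smooth complex structures on $\Sigma$. Let $\mathcal L_k$ be the space of $L^2$ one-forms on $\Sigma_k$. The two complex structures define norms on $\mathcal L_k$ that are equivalent uniformly in $k$. Fix a non-principal ultrafilter $\omega$. Let $\mathcal L_\omega$ be the Hilbert space of bounded sequences $(x_k)$ with $x_k\in\mathcal L_k$, modulo those with $\lim_\omega\|x_k\|=0$. A uniformly bounded sequence of operators $T_k$ induces an operator $T_\omega$.

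Every compact subset of $\Sigma_\infty$ embeds in $\Sigma_k$ for large $k$. So pushing forward compactly supported forms extends to a map $\iota\colon\mathcal L_\infty\to\mathcal L_\omega$. It is an isometry for both norms and commutes with conjugation.

Let $\pi_k^\tau$ be the orthogonal projection onto the $\tau$-holomorphic forms. By Kazhdan's theorem, $\|\pi_\omega^\tau\iota x\|=\|\pi^\tau_\infty x\|$ for compactly supported $x$, and hence for all $x$. Applying this to the image and the kernel of $\pi^\tau_\infty$ gives
\begin{equation}\label{eq:intertwine}
\pi^\tau_\omega\,\iota=\iota\,\pi^\tau_\infty.
\end{equation}
The same holds for the projection $\pi_k=\pi_k^{\tau_0}$ and for its conjugate $\overline\pi_k$.

Identify $H_k$ with the $\tau_0$-harmonic forms, and put $Z_k=P_k(\tau)$. The class of a closed form $\eta$ is $\pi_k\eta+\overline\pi_k\eta$. So $Z_k\pi_k\eta=\overline\pi_k\eta$ whenever $\eta$ is $\tau$-holomorphic. At level $\infty$, every $\alpha\in F_0$ is $\pi_\infty\eta$ for such an $\eta$. By (\ref{eq:intertwine}), $\iota\eta$ is represented by a sequence of $\tau$-holomorphic forms. Hence
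$$Z_\omega\,\iota\alpha=Z_\omega\pi_\omega\iota\eta=\overline\pi_\omega\iota\eta=\iota\,Z_\infty\alpha.$$

By the mean value property, evaluation of holomorphic forms at $z\in\D$ is the inner product with a compactly supported form $\xi_z$. The Bergman kernel vector $\kappa_z^k$ of level $k$ is $\pi_k$ applied to the pushforward of $\xi_z$. So the sequence $(\kappa^k_z)$ represents $\iota\kappa_z^\infty$. It follows that the three quantities
$$\|\kappa_z^k\|,\qquad\|Z_k\kappa^k_z\|,\qquad\langle Z_k\kappa_z^k,\overline{\kappa^k_z}\rangle$$
converge along $\omega$ to their values at level $\infty$. Since $\omega$ was arbitrary, they converge in the usual sense. They are uniformly bounded for $z\in D$, so dominated convergence gives $a_k(P_k(\tau_0),P_k(\tau))\to a(\tau)$ and $S_k(Z_k)\to S_\infty(Z_\infty)$. The last limit is $\tau$ by (\ref{eq:inverse}).
\end{proof}

\end{document}
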